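\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\half}{{\textstyle\frac12}}
\renewcommand{\o}{\omega}

\title[Lagrangian two-spheres]{Floer homology does not classify Lagrangian two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Seidel \cite{seidel99} discovered that a smooth isotopy class of two-spheres in a symplectic four-manifold can split into infinitely many Lagrangian isotopy classes. To separate two spheres $L$ and $L'$, he exhibited a third one $K$ with $HF(L,K)\not\cong HF(L',K)$. This raises the question whether the method is complete: if two Lagrangian spheres in an exact symplectic four-manifold are smoothly isotopic, and isomorphic in the Fukaya category, must they be Lagrangian isotopic? The answer is yes in $T^*S^2$ by a theorem of Hind \cite{hind}. It is also yes in the affine surfaces of \cite{seidel99}, by the work of Wu \cite{wu} and Khovanov--Seidel \cite{ks}. There is a parallel question for symplectic automorphisms, which are often studied through their action on the Fukaya category \cite{ks,sheridan-smith,hacking-keating}.

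We show that the answer to both questions is no, even in simply connected Stein surfaces. The knots which we construct are unstable: they are undone by taking the product with a circle. They therefore escape Floer homology, and also any other invariant of $L$ which can be recovered from $L\times S^1$.

Our conventions are as follows. Fukaya categories of Liouville domains are ungraded and have $\Z/2$-coefficients. Two objects $L,L'$ are isomorphic if there are classes in $HF(L,L')$ and $HF(L',L)$ whose two products are the units. In that case $HF(L,K)\cong HF(L',K)$ for all $K$. The Dehn twist along a Lagrangian sphere $L$ is denoted by $\tau_L$. Its symplectic isotopy class depends only on the Lagrangian isotopy class of $L$ \cite[Section 6]{seidel99}.

\begin{theorem}\label{th:main}
There are symplectic four-manifolds $U\subset V\subset M$ and Lagrangian two-spheres $L_r\subset U$, $r\in\Z$, with the following properties. $U$ is a Stein domain, $V$ is a simply connected Weinstein domain containing $U$ as a Liouville subdomain, and $M$ is closed and diffeomorphic to $K3\,\#\,2\overline{\CP{2}}$. Moreover:
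\begin{enumerate}
\item[(i)] The $L_r$ are all smoothly isotopic in $U$.
\item[(ii)] The $L_r$ are all isomorphic in the Fukaya category of $V$, and in that of any other Liouville domain which has $U$ as a Liouville subdomain.
\item[(iii)] If $\gamma$ is an embedded circle in a symplectic surface $\Sigma$, the products $L_r\times\gamma$ are all Hamiltonian isotopic in $U\times\Sigma$.
\item[(iv)] For $r\neq r'$ the twists $\tau_{L_r}$ and $\tau_{L_{r'}}$ are not symplectically isotopic in $M$. In particular, $L_r$ and $L_{r'}$ are not Lagrangian isotopic in $U$, $V$ or $M$.
\end{enumerate}
\end{theorem}

Rescaling by the Liouville flow shows that the spheres remain distinct in the completion of $V$. That completion is exact symplectomorphic to a simply connected Stein surface \cite{ce}. For automorphisms we obtain:

\begin{corollary}\label{th:corollary}
The automorphism $\phi=\tau_{L_1}\tau_{L_0}^{-1}$ of $V$ is isotopic to the identity through compactly supported diffeomorphisms, and $\phi(K)$ is isomorphic to $K$ in the Fukaya category for every closed exact Lagrangian surface $K\subset V$. Nevertheless, $\phi$ has infinite order in the compactly supported symplectic mapping class group of $V$, and in the symplectic mapping class group of $M$.
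\end{corollary}

The closest earlier work is that of Shevchishin and Smirnov \cite{shevchishin-smirnov}. They introduced \emph{elliptic twists}, which arise when a blown-up point is moved around an isolated holomorphic torus, and proved that these can have infinite order on a blown-up ruled surface. Smirnov \cite{smirnov} obtained related results for blow-ups of four-tori; the approach through families goes back to Kronheimer \cite{kronheimer}. Our spheres are the images of $L_0$ under the powers of an elliptic twist. What we add is an exact model in which the resulting knots are invisible to Floer theory, and an invariant which detects them in a simply connected manifold. This invariant measures a cycle swept out by holomorphic curves, an idea which goes back to McDuff \cite{mcduff87}.

An unstable phenomenon of a different kind was found by Mak and Smith \cite{mak-smith}: certain non-exact Lagrangian links in $S^2\times S^2$ are non-displaceable, although they are stably displaceable. In high dimensions, a counterexample to the nearby Lagrangian conjecture has recently been announced \cite{openai}. We know of no earlier example in dimension four of exact Lagrangian spheres satisfying (ii) and (iv).

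\section{An outline of the proof}

Let $N$ be a generic flat line bundle over an elliptic curve $T$. Blow up two points $p_1,p_2$ in one fibre, and remove the proper transform of that fibre. If neither point lies on the zero-section, the resulting surface has no compact curves, and $U$ is a domain in it. It contains a Lagrangian sphere $L_0$, the vanishing cycle for the collision of $p_1$ with $p_2$. We obtain $L_r$ by moving $p_1$ around the zero-section $r$ times.

This loop encircles the parameter value at which the zero-section survives as a compact curve. Now pass to a double cover of $T$. There are two copies of $p_1$, which can be moved independently, and a compact curve appears only if both lie on the zero-section. That condition has real codimension four, so the loop becomes contractible. Hence the $L_r$ become Lagrangian isotopic in a double cover of $U$. Parts (ii) and (iii) of the Theorem follow from this.

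To prove (iv) we implant the construction in a $K3$ surface, so that the exceptional classes $E_1,E_2$ and the class $F=[T]$ all have the smallest possible area. Then, for any tame almost complex structure, the tori in class $F$ avoid the two exceptional spheres. Join these spheres by an arc. In a one-parameter family of almost complex structures one can count how often a torus crosses the arc. Since the total number of tori in a $K3$ surface is zero, this count depends only on the ends of the family. One obtains an action of a group of symplectic mapping classes on $\Z$. Moving $p_1$ around $T$ acts as a translation, and $\tau_{L_0}$ acts as a reflection. Therefore the $\tau_{L_r}$ act as distinct reflections.

\section{Tori and arcs}\label{sec:tori}

Let $(M,\o)$ be a closed simply connected symplectic four-manifold with $[\o]$ integral. Let $E_1,E_2,F\in H_2(M;\Z)$ be pairwise orthogonal classes of area $1$. We assume that $E_1$ and $E_2$ are represented by embedded symplectic spheres of self-intersection $-1$, and that $F\cdot F=c_1(F)=0$.

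We use the standard theory of closed holomorphic curves \cite{mcduff-salamon}; see \cite{taubes} for the case of embedded tori. Let $J$ be an $\o$-tame almost complex structure. A stable $J$-holomorphic map of area $1$ has exactly one nonconstant component, and that component is simple. This has the following consequences.
\begin{enumerate}
\item[(a)] For every $J$ the class $E_i$ contains a unique $J$-holomorphic sphere $C_i(J)$. It is embedded and depends smoothly on $J$ \cite{mcduff90,hls}.
\item[(b)] By the adjunction formula, a $J$-holomorphic curve in class $F$ is either an embedded torus or a singular rational curve. The respective moduli spaces have virtual dimension $0$ and $-2$. For $J$ in a compact family, a sequence of tori has a convergent subsequence unless it accumulates on one of the rational curves.
\item[(c)] By positivity of intersections, every $J$-holomorphic curve in class $F$ is disjoint from $C_1(J)\cup C_2(J)$.
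\end{enumerate}

Call $J$ \emph{regular} if there are no rational curves in class $F$ and the tori are cut out transversely. The same term will be used for one-parameter families. Regularity is generic in both cases, and the moduli spaces of tori are then compact oriented manifolds. In particular the signed number $\Gr(F)$ of tori is independent of the regular $J$. The definition of this number does not involve $E_1,E_2$. For the rest of the section we assume that
\begin{equation}\label{eq:vanishing}
\Gr(F)=0.
\end{equation}

A \emph{marking} is a pair $x=(J,a)$, where $J$ is regular and $a:[0;1]\to M$ is a smooth path from $C_1(J)$ to $C_2(J)$ which misses all tori in class $F$. Since $M$ is simply connected, any two markings $x_0,x_1$ can be joined by a family $(J_t,a_t)$, $0\leq t\leq1$, in which $(J_t)$ is regular and $a_t$ runs from $C_1(J_t)$ to $C_2(J_t)$. The $J_t$-holomorphic tori form a compact oriented three-manifold, the universal curve, which maps to $[0;1]\times M$. Define
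\[
n(x_0,x_1)\in\Z
\]
to be its intersection number with the square $(t,l)\mapsto(t,a_t(l))$. This makes sense because, by (c) and the definition of a marking, no intersections occur on the boundary of the square.

\begin{lemma}\label{th:well-defined}
The number $n(x_0,x_1)$ does not depend on the family. Hence $n(x_0,x_1)+n(x_1,x_2)=n(x_0,x_2)$.
\end{lemma}

\begin{proof}
We must show that the intersection number vanishes for a loop $(J_t,a_t)$, $t\in S^1$. Extend $(J_t)$ to a generic family $(J_b)$, $b\in\R^2$. The universal curve over the moduli space of tori is an oriented four-manifold, with an evaluation map $ev$ to $\R^2\times M$. Over any compact subset of $\R^2$ there are only finitely many rational curves in class $F$. Let $\mathcal R\subset\R^2\times M$ be the union of all these rational curves. By (b), $ev$ is proper over the complement of $\mathcal R$.

The spheres $C_i(J_b)$ form two $S^2$-bundles over the unit disc. Extend the loops $a_t(0)$ and $a_t(1)$ to sections of these bundles. The two sections and the annulus $(t,a_t(l))$ fit together to give a map $\Gamma:S^2\to(\R^2\times M)\setminus\mathcal R$. The sections miss the image of $ev$ by (c). Hence the number to be computed is $\pm\,\Gamma\cdot ev$.

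Deform $\Gamma$ to a sphere $\Gamma'$ in $\{b_0\}\times M$, where $J_{b_0}$ is regular. The homotopy has dimension three and $\mathcal R$ has codimension four, so a generic homotopy misses $\mathcal R$. It follows that
\[
\Gamma\cdot ev=\Gamma'\cdot ev=\pm\Gr(F)\,([\Gamma']\cdot F)=0.\qedhere
\]
\end{proof}

Let $\mathcal G$ be the group of symplectic automorphisms of $M$ which fix $F$ and preserve the set $\{E_1,E_2\}$. Put $\sgn(f)=-1$ if $f\in\mathcal G$ exchanges $E_1$ and $E_2$, and $\sgn(f)=1$ otherwise. $\mathcal G$ acts on markings by $f(J,a)=(f_*J,f\circ a)$, where the path is reversed if $\sgn(f)=-1$. Thus $n(fx_0,fx_1)=\sgn(f)\,n(x_0,x_1)$. Fix a marking $x$ and set
\[
\nu(f)=n(x,fx).
\]
Lemma \ref{th:well-defined} gives
\begin{equation}\label{eq:cocycle}
\nu(ff')=\nu(f)+\sgn(f)\,\nu(f').
\end{equation}
If $(f_t)$ is a symplectic isotopy starting at the identity, there are no intersections in the family $f_tx$, so $\nu(f_1)=0$. Therefore $\nu(f)$ depends only on the symplectic isotopy class of $f$.

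\begin{proposition}\label{th:criterion}
Let $L\subset M$ be a Lagrangian sphere in class $\pm(E_1-E_2)$, and $e$ a symplectic automorphism which acts trivially on homology. Then the twists along the spheres $e^r(L)$ lie in $\mathcal G$, have sign $-1$, and satisfy
\[
\nu(\tau_{e^r(L)})=\nu(\tau_L)+2r\,\nu(e).
\]
\end{proposition}

\begin{proof}
On homology $\tau_L$ acts by $A\mapsto A+(A\cdot L)L$. This fixes $F$ and exchanges $E_1$ with $E_2$. Now apply \eqref{eq:cocycle} to $\tau_{e^r(L)}=e^r\tau_Le^{-r}$.
\end{proof}

\section{Isotopies in a covering}\label{sec:coverings}

In this section $(U,\o=d\lambda)$ is a four-dimensional Liouville domain and $L,L'\subset U$ are Lagrangian spheres. We say that they \emph{become isotopic} in a covering of $U$ if some lift of $L$ is Lagrangian isotopic to some lift of $L'$.

\begin{lemma}\label{th:floer}
Suppose that $L$ and $L'$ become isotopic in a finite covering $\widetilde U$. Then they are isomorphic in the Fukaya category of any Liouville domain which has $U$ as a Liouville subdomain.
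\end{lemma}

\begin{proof}
For suitable almost complex structures, holomorphic polygons with boundary on $L\cup L'$ stay inside $U$ \cite[Lemma 7.2]{abouzaid-seidel}. So it is enough to work in $U$. Fix isotopic lifts $\widetilde L,\widetilde L'$, and use perturbation data on $\widetilde U$ which are pulled back from $U$. Projection embeds the Floer complexes of the lifts into those of $L$ and $L'$.

Consider a polygon in $U$ all of whose inputs come from $\widetilde U$. Its domain is simply connected, so it has a unique lift with boundary on $\widetilde L$ and $\widetilde L'$. In particular its output comes from $\widetilde U$ as well. The same is true for the discs without inputs which define the units. Hence projection commutes with differentials and products, and preserves units. A Lagrangian isotopy of spheres is Hamiltonian, so there are mutually inverse classes in $HF(\widetilde L,\widetilde L')$ and $HF(\widetilde L',\widetilde L)$. Their projections are again mutually inverse.
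\end{proof}

The next argument uses Lagrangian suspension \cite{alp}. The double points are removed by a shear, in the spirit of Polterovich's embedding of a large ball into $T^2\times\R^2$ (see \cite{guth}).

\begin{proposition}\label{th:stabilization}
Suppose that $L$ and $L'$ become isotopic in a connected infinite cyclic covering of $U$. Then, for any embedded circle $\gamma$ in a symplectic surface $\Sigma$, the products $L\times\gamma$ and $L'\times\gamma$ are Hamiltonian isotopic in $U\times\Sigma$.
\end{proposition}

\begin{proof}
Let $\widehat U$ be the completion of $U$, and $\pi:Z\to\widehat U$ the covering. Represent the class in $H^1(\widehat U;\Z)$ which defines it by a closed one-form $\theta$ which, on the cylindrical end, is pulled back from $\partial U$. Write $\pi^*\theta=dh$. The values of $h$ at distinct points of a fibre of $\pi$ differ by at least $1$. The vector field $X$ with $i_X\o=\theta$ decays along the end, so it is complete. Its flow lifts to a symplectic flow $(f_a)$ on $Z$ which preserves $h$.

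Choose Lagrangian embeddings $i_v:S^2\to Z$, $v\in\R$, which equal a fixed lift of $L$ for $v\leq-\half$ and a fixed lift of $L'$ for $v\geq\half$. Define functions $H_v$ on $S^2$, of mean value zero, by $dH_v=\o(\partial_vi_v,Di_v\,\cdot)$. Fix a constant $C>2\max|H_v|$, the maximum being taken over all $v$ and all points.

Let $S^1=\R/2\pi\Z$, and give $T^*S^1$ the form $dp\wedge dq$. For any two functions $v,a:S^1\to\R$, put
\[
j(x,q)=f_{a(q)}(i_{v(q)}(x)),\qquad
K(x,q)=v'(q)H_{v(q)}(x)+a'(q)\,h(i_{v(q)}(x)).
\]
Then $j^*\o=dq\wedge dK$. Hence, for any constant $c$,
\begin{equation}\label{eq:suspension}
S^2\times S^1\longrightarrow\widehat U\times T^*S^1,\qquad
(x,q)\longmapsto(\pi j(x,q),\,q,\,K(x,q)+c)
\end{equation}
is a Lagrangian immersion. Take the unique $c$ for which it is exact.

Suppose that $|v'|\leq1$ everywhere, and that $a'\geq C$ wherever $|v|\leq\half$. Then \eqref{eq:suspension} is an embedding. Indeed, if $\pi j(x,q)=\pi j(x',q)$ with $x\neq x'$, then $i_{v(q)}(x)$ and $i_{v(q)}(x')$ are distinct points in one fibre of $\pi$. This forces $|v(q)|<\half$, and
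\[
|K(x,q)-K(x',q)|\geq C-2\max|H_v|>0.
\]

Now take $v_\sigma(q)=\sigma+\cos q$ for $-2\leq\sigma\leq2$. The closed set $B_\sigma=\{q:|v_\sigma(q)|\leq\half\}$ is never the whole circle, and it is empty for $\sigma=\pm2$. So there is a smooth family of functions $b_\sigma:S^1\to\R$ with
\[
\textstyle\int_{S^1}b_\sigma=0,\qquad b_\sigma\geq C\text{ on }B_\sigma,\qquad b_{\pm2}=0.
\]
To find it, solve these convex conditions locally in $\sigma$ and use a partition of unity. Put $a_\sigma(q)=\int_0^qb_\sigma$. Applied to $(v_\sigma,a_\sigma)$, formula \eqref{eq:suspension} gives an isotopy of exact Lagrangian submanifolds from $L\times S^1$ to $L'\times S^1$.

Given $\delta>0$, the backward Liouville flow of $\lambda+p\,dq$ moves the whole isotopy into the interior of $U\times\{|p|<\delta\}$. Meanwhile its two ends move through exact Lagrangian submanifolds of that region. Exact Lagrangian isotopies are induced by compactly supported Hamiltonians. Finally, for small $\delta$ one can identify $\{|p|<\delta\}$ with a neighbourhood of $\gamma$ in $\Sigma$.
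\end{proof}

Our isotopies will come from families of Liouville domains. If the parameter space is an interval or a disc, the completions can be identified by a smooth family of exact symplectomorphisms (see \cite[Proposition 11.8]{ce}; for a disc, apply the construction along the radii). Any compact family of Lagrangian spheres in the completions can be pushed into the domains by the backward Liouville flow. This has two consequences.
\begin{enumerate}
\item[(T1)] Along a path of Liouville domains, a Lagrangian sphere in the first one extends to a smooth family of Lagrangian spheres. We say that the sphere is \emph{transported} along the path.
\item[(T2)] If the path is a loop which bounds a disc of Liouville domains, the two ends of any such family are Lagrangian isotopic. The same holds for disjoint unions of spheres.
\end{enumerate}

\section{A family of Stein domains}\label{sec:stein}

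We normalize $d^c$ so that $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $T=\C/(\Z+i\Z)$, with coordinate $w=w_1+iw_2$ and area form $\o_T=dw_1\wedge dw_2$. For $\alpha\in\R^2$, let $N\to T$ be the flat line bundle obtained from $\C^2$ by the identifications
\[
(w,z)\sim(w+1,e^{2\pi i\alpha_1}z)\sim(w+i,e^{2\pi i\alpha_2}z).
\]
It carries the flat K\"ahler form $\o_N=\o_T+dd^c|z|^2$. The map
\begin{equation}\label{eq:product}
\Theta_\alpha(w,z)=\big(w+(\alpha_2-i\alpha_1)|z|^2,\;e^{-2\pi i(\alpha_1w_1+\alpha_2w_2)}z\big)
\end{equation}
is a symplectomorphism from $N$ to the product $(T\times\C,\o_T+dd^c|z|^2)$, and it preserves $|z|$.

Let $u$ be a Green's function on $T\setminus\{0\}$. This means that $dd^cu=\o_T$, and that $k=u+\log|w|^2$ is smooth near $0$. Then $e^{-u}$ is smooth on all of $T$. Since $u$ is unique up to a constant, it is invariant under $w\mapsto\pm\bar w$. Fix a small disc $D\subset T$ around $0$, over which we use the coordinates $(w,z)$. Fix also a cutoff function $\chi$, supported in $D$ and equal to $1$ near $0$.

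For a polynomial $g=(z-s_1)(z-s_2)$, let $P_g$ be the blow-up of $N$ along the ideal $(w,g)$. Let $S\subset P_g$ be the proper transform of the fibre $\{w=0\}$. Over $D$,
\[
P_g\setminus S=\{(w,y,z)\in D\times\C^2: wy=g(z)\},
\]
and $S$ is the curve $y=\infty$. If $s_1\neq s_2$, then $P_g$ is the blow-up at the points $p_i=(0,s_i)$, and we denote the exceptional classes by $E_1,E_2$. If $s_1=s_2$, it has one ordinary double point. In either case every exceptional curve meets $S$.

The function $G=|z-\chi(w)s_1|^2\,|z-\chi(w)s_2|^2$ extends by $|z|^4$ to all of $N$, and depends smoothly on the coefficients of $g$. Put
\[
\psi=|z|^2+\log(1+Ge^u).
\]
Near $w=0$ we have $\psi=|z|^2+\log(1+|y|^2e^k)$. So $\psi$ is a smooth proper nonnegative function on $P_g\setminus S$. With $\eta=1/y$,
\begin{equation}\label{eq:near-s}
dd^c\psi=dd^c\big(|z|^2+\log(|\eta|^2+e^k)\big)
\end{equation}
near $w=0$, and hence $dd^c\psi$ extends smoothly across $S$.

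We modify $\psi$ for large $|z|$. Write
\[
\psi=|z|^2+u+2\log|z|^2+\xi,\qquad \xi=\log\big((G+e^{-u})/|z|^4\big).
\]
Given a large number $R$, multiply $\xi$ by $\beta(|z|-R)$, where $\beta$ is a fixed function equal to $1$ on $(-\infty;-2]$ and to $0$ on $[-1;\infty)$. From now on $\psi$ denotes the modified function. It satisfies $dd^c\psi=\o_N$ for $|z|\geq R-1$. Define
\[
U_g=\{\psi\leq1\}.
\]

\begin{lemma}\label{th:positive}
There is an $R\geq10$ such that the following holds for all $\alpha$, and for all $g$ in a neighbourhood of $z^2$ which is independent of $\alpha$.
\begin{enumerate}
\item[(a)] The form $dd^c\psi$ is positive on $\{\psi\geq\half\}\cup S$.
\item[(b)] $U_g$ is compact, and $1$ is a regular value of $\psi$.
\item[(c)] If $s_1\neq s_2$, the projection induces an isomorphism $\pi_1(U_g)\to\pi_1(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local formulae do not involve $\alpha$. Since $dd^c\psi$ is standard outside a compact set, (a) and (b) are open conditions, and it suffices to check them for $g=z^2$. In that case $\xi$ tends to zero in $C^2$ as $|z|\to\infty$. So for large $R$, both $dd^c\psi>0$ and $\psi>1$ hold in the region $|z|\geq R-2$. We can now ignore the modification.

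Consider a point where $\psi>0$ and $w\neq0$. Then $z\neq0$, and $\psi=|z|^2+\log(1+e^v)$ with $v=2\log|z|^2+u$. Since $dd^cv=\o_T$,
\[
dd^c\psi\geq dd^c|z|^2+\frac{e^v}{1+e^v}\,\o_T>0.
\]
At the remaining points of $\{\psi>0\}\cup S$ we use the coordinates $(z,\eta)$, in which $w=\eta z^2$. Both summands in \eqref{eq:near-s} are plurisubharmonic, because $k$ is subharmonic. The first is degenerate only in the $\eta$-direction. The second is strictly subharmonic in that direction if $z=0$ or $\eta=0$. This proves (a).

The action $(w,y,z)\mapsto(w,t^2y,tz)$ increases $\psi$ with positive derivative wherever $\psi>0$, which proves (b). As $t\to0$ it retracts $U_{z^2}$ onto a copy of $T$. For $s_1\neq s_2$, the domain $U_g$ is obtained by smoothing the double point of $U_{z^2}$. Up to homotopy, $U_{z^2}$ is therefore $U_g$ with a three-cell attached. This proves (c).
\end{proof}

Fix such an $R$, and assume from now on that $\alpha\notin\Q^2$. Then the zero-section is the only irreducible compact curve in $N$. For on such a curve $|z|$ is constant by the maximum principle, so the curve is a leaf of the flat connection; and the leaves with $z\neq0$ are not compact.

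Call a smooth function on $U_g$ \emph{admissible} if it is strictly plurisubharmonic and equals $\psi$ near the boundary. If $s_1\neq s_2$, an admissible function $\varphi$ makes $(U_g,d^c\varphi)$ into a Liouville domain.

\begin{lemma}\label{th:stein}
If $g(0)\neq0$, then $U_g$ has an admissible function. In a smooth family of such domains one can choose admissible functions which depend smoothly on the parameter, extending any given choice over the boundary of the parameter space.
\end{lemma}

\begin{proof}
The irreducible compact curves in $P_g$ are the exceptional curves and the zero-section. All of them meet $S$, since $g(0)\neq0$. Thus $U_g$ is strictly pseudoconvex and has no compact curves. Its interior is therefore a Stein space \cite{narasimhan}, and carries a smooth strictly plurisubharmonic function $\rho$. Let $\kappa$ be a convex function which is constant on $(-\infty;0.6]$ and satisfies $\kappa(t)=t$ for $t\geq0.8$. Let $\kappa_1$ be equal to $1$ on $(-\infty;0.85]$ and to $0$ on $[0.95;\infty)$. Then $\kappa(\psi)+\delta\kappa_1(\psi)\rho$ is admissible for small $\delta>0$. The statement about families follows by a partition of unity, because strict plurisubharmonicity is an open and convex condition.
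\end{proof}

Choose a small $\epsilon>0$. For $|s|\leq\epsilon$, write $P(s)$ and $U(s)$ for the spaces associated to $g=(z-s)(z-2\epsilon)$. Choose a smooth family of admissible functions $\varphi_s$ over the circle $|s|=\epsilon$. The Stein domain of Theorem \ref{th:main} is
\[
U=U(\epsilon).
\]

\begin{lemma}\label{th:sphere}
$U$ contains a Lagrangian sphere $L_0$ whose class in $P(\epsilon)$ is $\pm(E_1-E_2)$.
\end{lemma}

\begin{proof}
Consider $g_t=(z-\frac32\epsilon)^2-t$. For $t$ in a complex neighbourhood of $[0;\epsilon^2/4]$ we have $g_t(0)\neq0$, so there is a family of admissible functions. We can take it to be $\varphi_\epsilon$ at $t=\epsilon^2/4$, where $U_{g_t}=U$. Near the double point of $U_{g_0}$, the total space of the family has coordinates $(w,y,z)$, and $t=(z-\frac32\epsilon)^2-wy$ has a nondegenerate critical point. Adding a large multiple of $|t|^2$ to the admissible functions gives a K\"ahler potential on the total space, without changing the forms on the fibres. For small $t>0$, the vanishing cycle is a Lagrangian sphere in $U_{g_t}$ \cite[Section 1]{seidel03}. It lies over $D$, so its class is a combination of $E_1$ and $E_2$. It misses $S$ and has self-intersection $-2$, so the class is $\pm(E_1-E_2)$. Now transport it to $t=\epsilon^2/4$.
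\end{proof}

For $r\in\Z$, define $L_r\subset U$ by transporting $L_0$ along the path of domains $U(\epsilon e^{2\pi it})$, with $t$ going from $0$ to $r$. Let $\widetilde U\to U$ be the pullback of the double covering $\widetilde T=\C/(2\Z+i\Z)\to T$.

\begin{proposition}\label{th:cover}
Every $L_r$ is smoothly isotopic to $L_0$ in $U$. The preimages of $L_r$ and $L_0$ in $\widetilde U$ are Lagrangian isotopic.
\end{proposition}

\begin{proof}
The $U(s)$ form a smooth fibre bundle over the whole disc $|s|\leq\epsilon$. In a trivialization of this bundle, the family of spheres which defines $L_r$ becomes a smooth isotopy.

For the second statement, pull back $N$ and $u$ to $\widetilde T$. There are two copies of $D$. Carry out the construction of this section with $(z-s')(z-2\epsilon)$ over the first one and $(z-s'')(z-2\epsilon)$ over the second. This gives domains $\widetilde U(s',s'')$ for $|s'|,|s''|\leq\epsilon$, and $\widetilde U(s,s)$ is the double cover of $U(s)$. They are small deformations of the double cover of $U_{z^2}$. Hence parts (a) and (b) of Lemma \ref{th:positive} hold for them, provided that $\epsilon$ is small.

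The pullback of $N$ still has infinite holonomy. So the only possible compact curve in $\widetilde U(s',s'')$ is the proper transform of the zero-section. This curve meets the first copy of $S$ if $s'\neq0$, and the second if $s''\neq0$. The proof of Lemma \ref{th:stein} therefore applies over the punctured bidisc
\[
\{(s',s''):|s'|,|s''|\leq\epsilon\}\setminus\{(0,0)\},
\]
which is simply connected. Fill the loop $s'=s''=\epsilon e^{2\pi it}$, with $t$ going from $0$ to $r$, by a disc in this space. Extend the pullbacks of the $\varphi_s$ to admissible functions over that disc. The claim now follows from (T2), applied to the preimages of the spheres which define $L_r$.
\end{proof}

\section{Gluing into a $K3$ surface}\label{sec:k3}

The first Lemma, and part (c) of the second, are needed only for the construction of $V$. For $j=1,2$ and $c\in\R/\Z$, consider the straight Lagrangian cylinder
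\[
A_j(c)=\{w_j=c\}\times\{z\in\R:(-1)^jz>0\}\subset T\times\C.
\]
We identify the region $|z|\geq R-1$ of $P(s)$ with the corresponding region of $T\times\C$ by means of \eqref{eq:product}.

\begin{lemma}\label{th:cylinders}
If $\alpha$ and $\epsilon$ are sufficiently small, there are disjoint embedded Lagrangian cylinders $Z_1,Z_2\subset\{\psi\geq1,\ |z|\leq R\}\subset P(\epsilon)\setminus S$ with the following properties. Near $|z|=R$, the cylinder $Z_j$ agrees with $A_j(c_j)$ for some $c_j$. Its other end is a Legendrian circle in $\partial U$, near which $Z_j$ is tangent to the Liouville field of $d^c\psi$. The two Legendrian circles generate $\pi_1(U)\cong\Z^2$.
\end{lemma}

\begin{proof}
Consider first the limiting case $\alpha=0$, $g=z^2$. The maps $(w,z)\mapsto(\mp\bar w,\bar z)$ are antiholomorphic and preserve $\psi$, and $A_j(\half)$ lies in the fixed set of one of them. Hence $d^c\psi$ vanishes on $A_j(\half)$, and the Liouville field is tangent to it. This field is the gradient of $\psi$. It has no zeros on the part of $A_j(\half)$ where $\psi\geq1$, because $\psi$ increases radially, and it increases $|z|$ where $|z|\geq R-1$. Therefore the flow lines which start on the Legendrian circle $A_j(\half)\cap\{\psi=1\}$ sweep out the cylinder up to $|z|=R$.

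For small $\alpha$ and $\epsilon$, the function $\psi$ and the form $d^c\psi$ near this compact cylinder are $C^\infty$-close to those of the limiting case. Gray's theorem gives a nearby Legendrian circle in $\partial U$. Its flow lines form a nearby Lagrangian cylinder. In the region $R-1\leq|z|\leq R$, this is the graph of a small closed one-form over $A_j(\half)$. Write that form as a multiple of $dw_{3-j}$ plus the differential of a small function, and cut the function off near $|z|=R$. The resulting cylinder ends in a translate of $A_j(\half)$. The last assertion follows from Lemma \ref{th:positive}(c).
\end{proof}

Fix $\alpha\notin\Q^2$ and $\epsilon$ so small that all the preceding results apply.

\begin{lemma}\label{th:k3}
There is an integral symplectic form $\o_X$ with $c_1=0$ on the $K3$ manifold $X$ such that:
\begin{enumerate}
\item[(a)] $X$ contains the symplectic product $T\times\{|z|\leq R\}$.
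\item[(b)] The class $F=[T]$ has $\Gr(F)=0$ in $X$.
\item[(c)] Outside $T\times\{|z|<R\}$, the cylinders $A_1(c_1)$ and $A_2(c_2)$ can be capped off smoothly by two disjoint embedded Lagrangian discs.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an elliptic $K3$ surface $\pi:X\to\CP{1}$ with a section and $24$ nodal fibres. The section plus three times the fibre is an ample class. Let $\o_0$ be a K\"ahler form in it; the fibres have area $1$. Over a small disc $B$ of regular values, choose a trivialization $\pi^{-1}(B)\cong T\times B$ in which $\o_0$ restricts to $\o_T$ on each fibre. Then $\o_0-\o_T=d\mu$ on $T\times B$, for some one-form $\mu$. Let $\chi_B$ be a cutoff function on the base which is supported in $B$ and equals $1$ on a smaller disc $B'$. With $\o_{FS}$ of area $1$, put
\[
\o_X=\o_0-d(\chi_B\mu)+m\,\pi^*\o_{FS}.
\]
The middle term vanishes on the fibres. By Thurston's argument, for a large integer $m$ the form $\o_X$ is symplectic, and so is the linear path from it to the K\"ahler form $\o_0+m\,\pi^*\o_{FS}$. Over $B'$ it is a product. Thus $X$ contains $T\times\{|z|\leq R'\}$, where $R'\to\infty$ as $m\to\infty$. This gives (a).

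By the local Torelli theorem, there are arbitrarily small deformations of the complex structure for which $F$ is not of type $(1,1)$. They are tamed by $\o_0+m\,\pi^*\o_{FS}$ and have no curves in class $F$. Together with Moser's theorem, this proves (b).

The fibration has two disjoint vanishing paths whose vanishing cycles form a basis of the first homology of the fibre \cite[Chapter 8]{gompf-stipsicz}. We can assume that in $\{|z|\leq R'\}$ they are the negative and positive real axis. We can also choose the trivialization so that the $j$-th vanishing cycle is homotopic to $\{w_j=0\}$. The two thimbles are disjoint Lagrangian discs \cite[Section 1]{seidel03}. They do not depend on $m$, and over $B'$ each is the product of an embedded circle in $T$ with a ray. The $j$-th circle is Hamiltonian isotopic to a straight one, which we can take to be $\{w_j=c_j\}$ after translating $T$. Between $|z|=R$ and $|z|=R'$, replace the product by the Lagrangian suspension of this isotopy. If $R'$ is large the isotopy can be run slowly, so that the suspension stays over a thin strip around the ray. This proves (c).
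\end{proof}

Identify $T\times\{|z|\leq R\}\subset X$ with $\{|z|\leq R\}\subset N$ by \eqref{eq:product}. For $|s|\leq\epsilon$, let $M(s)$ be the blow-up of $X$ at $p_1=(0,s)$ and $p_2=(0,2\epsilon)$, formed with the complex structure of $N$. It contains $\{|z|\leq R\}\subset P(s)$. For $|s|=\epsilon$, define a symplectic form on $M(s)$ by
\[
\o_s=\begin{cases}
dd^c\varphi_s&\text{on }U(s),\\
dd^c\psi&\text{on the rest of }\{|z|\leq R\},\\
\o_X&\text{elsewhere.}
\end{cases}
\]
The closed manifold of Theorem \ref{th:main} is $(M,\o)=(M(\epsilon),\o_\epsilon)$.

\begin{lemma}\label{th:hypotheses}
For $|s|=\epsilon$, the manifold $(M(s),\o_s)$ and the classes $E_1,E_2,F$ satisfy all the assumptions of Section \ref{sec:tori}. There is a smooth family of regular $\o_s$-tame almost complex structures $J_s$ which agree with the complex structure of $P(s)$ on $\{|z|\leq R\}$. The zero-section is the only $J_s$-holomorphic torus in class $F$ which meets $\{|z|\leq1\}$.
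\end{lemma}

\begin{proof}
The function $\varphi_s-\psi$ has compact support in the interior of $U(s)$, so we may compute periods with $dd^c\psi$. On each exceptional curve this form is $dd^c\log(1+|y|^2e^{k(0)})$, which has area $1$. Away from these curves it equals $\o_N+dd^c\ell$, where $\ell=\psi-|z|^2-u$. The function $\ell$ is smooth on $N\setminus\{p_1,p_2\}$, and equals $2\log|z|^2$ near $|z|=R$. Stokes' theorem then gives
\[
\o_s(A)=\o_X(A)+2\,A\cdot F\qquad\text{for }A\in H_2(X;\Z).
\]
So $[\o_s]$ is integral and $F$ has area $1$.

Choose an $\o_X$-tame almost complex structure $J_X$ on $X$ which is that of $N$ on $\{|z|\leq R\}$ and is generic elsewhere. The only curve in class $F$ which is contained in $\{|z|\leq R\}$ is the zero-section. It is cut out transversely, because its normal bundle is nontrivial of degree zero. All other curves in class $F$ are simple and enter the region where $J_X$ is generic. Hence $J_X$ is regular.

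Suppose that one of these other curves meets $\{|z|\leq1\}$. It also reaches $|z|=R$, and $R\geq10$. So it passes through the centres of two disjoint Euclidean balls of radius $\half$ for the flat K\"ahler metric on $\{|z|<R\}$. By monotonicity its area is at least $\pi/2>1$, a contradiction.

Let $J_s$ be the blow-up of $J_X$. It is tamed by $\o_s$, and its exceptional curves are symplectic spheres in the classes $E_1,E_2$. A $J_s$-holomorphic curve in class $F$ is disjoint from them. Hence such curves are precisely the $J_X$-holomorphic curves in class $F$ which miss $p_1$ and $p_2$. Since $s\neq0$, we have just seen that all of them do. Therefore $J_s$ is regular, and \eqref{eq:vanishing} follows from Lemma \ref{th:k3}(b).
\end{proof}

The classes $[\o_s]$ are locally constant. By Moser's theorem there is a smooth family of symplectomorphisms
\[
\rho_t:M\longrightarrow M(\epsilon e^{2\pi it}),\qquad t\in\R,
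\]
with $\rho_0=\id$ and $\rho_{t+1}=\rho_t\circ\rho_1$. Put $e=\rho_1$. It acts trivially on homology, because the $M(s)$ form a smooth fibre bundle over the disc $|s|\leq\epsilon$.

\begin{lemma}\label{th:crossing}
$\nu(e)=\pm1$.
\end{lemma}

\begin{proof}
The curve $S\subset P(s)$ has coordinate $z$, and it meets the exceptional spheres at $z=s$ and $z=2\epsilon$. Let $a_s$ be the straight segment in $S$ between these points. Take $x=(J_\epsilon,a_\epsilon)$ as the marking which defines $\nu$. Pulling back $(J_s,a_s)$, $s=\epsilon e^{2\pi it}$, by $\rho_t$ for $0\leq t\leq1$ gives a family from $x$ to $e^{-1}x$. By Lemma \ref{th:hypotheses}, the only torus which the segments can meet is the zero-section. The intersections therefore correspond to the zeros of
\[
(t,l)\longmapsto(1-l)\,\epsilon e^{2\pi it}+2l\epsilon,\qquad 0\leq t,l\leq1.
\]
There is exactly one, at $(t,l)=(\frac12,\frac13)$, and it is nondegenerate. Hence $\nu(e^{-1})=\pm1$, and $\nu(e)=-\nu(e^{-1})$ by \eqref{eq:cocycle}.
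\end{proof}

\section{Proof of Theorem \ref{th:main}}

We have already defined $U$, $M$ and the $L_r$. The cylinders of Lemma \ref{th:cylinders} and the caps of Lemma \ref{th:k3}(c) form two disjoint Lagrangian discs in $M$. They lie outside the interior of $U$, have Legendrian boundary on $\partial U$, and are tangent to the Liouville field near that boundary. By the Lagrangian neighbourhood theorem, they are the cores of two Weinstein handles attached to $U$ inside $M$ \cite{weinstein,ce}. Let $V$ be the resulting Weinstein domain. The attaching circles generate $\pi_1(U)$, so $V$ is simply connected.

Part (i) is the first statement of Proposition \ref{th:cover}. Its second statement says that $L_0$ and $L_r$ become isotopic in $\widetilde U$, so (ii) follows from Lemma \ref{th:floer}. The isotopy lifts further to the infinite cyclic covering of $U$ which is pulled back from $\C/i\Z\to T$. Hence (iii) follows from Proposition \ref{th:stabilization}.

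To prove (iv), let $L_t\subset U(\epsilon e^{2\pi it})$ be the family of spheres which defines $L_r$. Then $\rho_t^{-1}(L_t)$ is a Lagrangian isotopy in $M$ from $L_0$ to $e^{-r}(L_r)$. So $L_r$ is Lagrangian isotopic to $e^r(L_0)$. Proposition \ref{th:criterion}, together with Lemmas \ref{th:sphere} and \ref{th:crossing}, gives
\begin{equation}\label{eq:final}
\nu(\tau_{L_r})=\nu(\tau_{L_0})\pm2r,
\end{equation}
where the sign is independent of $r$. Since $\nu$ is invariant under symplectic isotopy, these twists are pairwise non-isotopic. \qed

\begin{proof}[Proof of Corollary \ref{th:corollary}]
Both $\tau_{L_0}$ and $\tau_{L_1}$ have sign $-1$. By \eqref{eq:cocycle} and \eqref{eq:final}, $\phi$ has sign $1$ and $\nu(\phi)=\nu(\tau_{L_1})-\nu(\tau_{L_0})=\pm2$. Hence $\nu(\phi^k)=\pm2k$. This shows that $\phi$ has infinite order in $M$, and therefore in $V$.

The smooth isotopy class of a Dehn twist is determined by the sphere together with an orientation-preserving identification of its normal bundle with $T^*S^2$. For a parametrized sphere that identification is unique up to homotopy, because $\pi_2(SO(2))=0$. So (i) implies that $\tau_{L_1}$ and $\tau_{L_0}$ are isotopic through compactly supported diffeomorphisms.

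Finally, Seidel's exact triangle identifies $\tau_L(K)$, as a twisted complex over the Fukaya category, with the cone of the evaluation map $CF(L,K)\otimes L\to K$ (see \cite[Corollary 17.17]{seidel08}, and \cite{keating} for the ungraded setting). Up to isomorphism this cone depends only on the isomorphism class of $L$. By (ii), $\tau_{L_1}(K')\cong\tau_{L_0}(K')$ for all $K'$. Taking $K'=\tau_{L_0}^{-1}(K)$ gives $\phi(K)\cong K$.
\end{proof}

\begin{remarks}
(a) The proof of Lemma \ref{th:floer} does not depend on the choice of coefficients. It works over $\Z$, and for Floer homology twisted by a two-dimensional cohomology class, since such a class can be pulled back to $\widetilde U$. So these refinements do not distinguish the $L_r$ either.

(b) Our examples have $c_1(U)\neq0$, because $U(0)$ contains a holomorphic torus of self-intersection $-1$. The construction depends on that torus. We do not know whether Lagrangian spheres as in Theorem \ref{th:main} can exist in a Liouville four-manifold with $c_1=0$.
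\end{remarks}

\end{document}
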